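\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Db}{\overline{\mathbb D}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\begin{document}
\title{Bisectional curvature and quotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A lower bound on the holomorphic bisectional curvature strongly restricts the underlying complex structure. The basic global result is the solution of Frankel's conjecture by Mori and by Siu and Yau.

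\begin{thm}[\cite{Mo}, \cite{SY}]
A compact K\"ahler manifold with positive bisectional curvature is biholomorphic to a projective space.
\end{thm}

On the local side, G. Liu \cite{Li1} showed that non-collapsed limits under such a bound are normal complex spaces. Lee and Tam improved this as follows.

\begin{thm}[\cite{LT}]
A non-collapsed pointed Gromov--Hausdorff limit of complete K\"ahler manifolds with bisectional curvature uniformly bounded below is homeomorphic to a complex manifold.
\end{thm}

Lott \cite{Lo} then introduced lower bounds on the bisectional curvature for singular K\"ahler spaces, as a complex analogue of Alexandrov geometry. He showed that quotient singularities occur in these spaces, and left open which other singularities do \cite[after Proposition 5.5]{Lo}.

In this paper we show that no others occur, provided the space is normal and the metric is smooth outside an analytic subset. We work with the following metrics.

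\begin{defi}\label{metric}
Let $X$ be a normal complex space. A singular K\"ahler metric on $X$ is a current $\omega$, locally of the form $\ddb\varphi$ with $\varphi$ bounded and plurisubharmonic (psh), such that:

\noindent i) $\omega$ is a smooth K\"ahler form on $X^\circ=X\setminus A$, where $A\supseteq X_\sing$ is a nowhere dense closed analytic subset;

\noindent ii) near each point of $X_\reg$, $\omega$ dominates a smooth K\"ahler form.
\end{defi}

Condition ii) is automatic if $A=X_\sing$. Along a divisor it allows cone angles up to $2\pi$. We write $\mathrm{Bis}(\omega)\geq\kappa$ if
$$R(v,\bar v,w,\bar w)\,\geq\,\kappa\,|v|^2|w|^2\quad\text{on }X^\circ .$$
A point $x\in X$ is a quotient singularity if $(X,x)\cong(\C^n,0)/G$ for a finite, possibly trivial, group $G\subset GL_n(\C)$.

\begin{thm}\label{local}
A point $x$ of a normal complex space is a quotient singularity if and only if some neighborhood of $x$ carries a singular K\"ahler metric with $\mathrm{Bis}(\omega)\geq-K$ for a constant $K$.
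\end{thm}

We assume no upper curvature bound and no approximation by smooth metrics. The singularity need not be isolated, log terminal or $\mathbb Q$-Gorenstein. The remaining hypotheses are needed. Near any normal singularity, a K\"ahler form on a resolution has bounded curvature, but may fail to have bounded potentials. The pull-back of the flat metric by a finite map to $\C^n$ satisfies everything except possibly ii). The Ricci-flat cone metric on $\{xy=zw\}$ shows that a Ricci bound is not enough.

Lott's condition is stated in terms of a distance $d$. Put $d_p=d(p,\cdot)$, and let $d^2_{K,p}=d_p^2+O(d_p^4)$ be the explicit function of $d_p$ defined in \cite[(1.1)]{Lo}. A metric K\"ahler space has continuous psh local potentials $\varphi$, and it has ``$BK\geq K$'' if $\varphi-d^2_{K,p}/2$ is psh for every $p$.

\begin{cor}\label{lott}
Let $X$ be a normal metric K\"ahler space with ``$BK\geq K$'' whose distance $d$ is a length metric. Suppose that, outside a nowhere dense closed analytic subset, $\ddb\varphi$ is a smooth K\"ahler form and $d$ is locally its Riemannian distance. Then $X$ has only quotient singularities.
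\end{cor}

Lott's definition also allows metrics which are not smooth on any Zariski open set. The corollary does not cover these.

The local theory also gives Frankel's conjecture for singular spaces. By a finite quotient of a weighted projective space we mean $\mathbb P(a_0,\dots,a_n)/G$, where $G\subset GL_{n+1}(\C)$ is finite and commutes with the weighted $\C^*$-action.

\begin{thm}\label{global}
Let $Y$ be a connected compact normal K\"ahler space of positive dimension. Some K\"ahler class on $Y$ contains a singular K\"ahler metric with $\mathrm{Bis}(\omega)\geq\kappa>0$ if and only if $Y$ is a finite quotient of a weighted projective space.
\end{thm}

The closest earlier result is the Sasakian Frankel theorem of He and Sun \cite{HS}, which treats smooth metrics on polarized orbifolds. In Theorem \ref{global} the orbifold structure is a conclusion, and the metric need not be smooth in the orbifold charts.

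Both theorems follow from one criterion, which needs only a Finsler form of positivity.

\begin{defi}\label{pair}
Let $X$, $A$ and $X^\circ$ be as above. An admissible pair $(\varphi,N)$ consists of a bounded psh function $\varphi$ on $X$, smooth and strictly psh on $X^\circ$, and a psh function $N\geq0$ on the total space of $T^*X_\reg$, such that $N(\lambda\alpha)=|\lambda|N(\alpha)$ and
\begin{equation}\label{dual}
|\alpha(v)|\,\leq\,N(\alpha)\,|v|_\varphi\quad\text{on }X^\circ.
\end{equation}
Here $|\cdot|_\varphi$ is the norm of the metric $\ddb\varphi$.
\end{defi}

\begin{thm}\label{criterion}
Suppose that $X$ has an admissible pair. Let $\beta$ be a holomorphic map from the unit disc $\D$ to $X$ with $\beta(\D\setminus\{0\})\subseteq X^\circ$. If the image of some radius has finite length near $0$, then $\beta(0)$ is a quotient singularity.
\end{thm}

The proof uses limits of holomorphic discs in $X_\reg$. In Section 3 we show by a dimension count that such a limit meets only quotient singularities. In Section 4 we push the center of a disc into the given point.

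The count is a local counterpart of Mori's count of rational curves \cite{Mo}; see \cite{LZ} for counts of orbifold curves in the study of cone singularities. The reduction to finite dimensions follows the idea of the Grinberg--Kazhdan--Drinfeld theorem on arc spaces (\cite{GK}, \cite{Dr}). A different criterion was recently proved by Z. Xu \cite{Xu} and Z. Liu \cite{Li2} with algebraic methods: a normal finite image of a smooth germ is a quotient singularity. We do not use it, as the finite cover that we construct is only known to be normal.

\section{Basic estimates}

In Sections 2--4, $X$ is a connected normal closed analytic subset of a ball in $\C^m$, of dimension $n\geq2$, with an admissible pair $(\varphi,N)$. All discs are holomorphic, and $\D_r$ is the disc of radius $r$.

We often use the extension theorems of Grauert and Remmert \cite{GR}. On a normal space, a psh function defined outside a nowhere dense analytic subset extends uniquely if it is locally bounded above. This bound is automatic if the subset has codimension at least two.

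\begin{lem}\label{bounded}
i) Over a compact subset of $X$ we have $N(\alpha)\leq C_0|\alpha|$, where $|\alpha|$ is the Euclidean norm.

\noindent ii) Let $g:S\to X$ be a holomorphic map from a normal space such that $g^{-1}(X_\sing)$ has codimension at least two. Let $\mathcal F$ be a vector bundle on $S$ which is identified with $g^*TX$ outside this set. Then $N$ extends to a psh, hence locally bounded, function on the total space of $\mathcal F^*$.
\end{lem}
\begin{proof}
For i), extend the psh function $(y,a)\mapsto N(\sum a_j\,dz_j|_y)$ from $X_\reg\times\C^m$ to $X\times\C^m$. For ii), apply the extension theorem on $\mathcal F^*$.
\end{proof}

The boundedness of $\varphi$ enters through the next lemma.

\begin{lem}\label{variation}
Let $\mathbb B\subset\C^k$ be a ball and $F:\D\times\mathbb B\to X$ a holomorphic map. Assume that $F(0,\cdot)$ is constant and that no disc $F(\cdot,s)$ lies in $A$. Then for almost every $s$, each field $\xi=\partial F/\partial s_j(\cdot,s)$ satisfies
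$$|\xi|_\varphi\in L^2_{\rm loc}(\D),\qquad \liminf_{r\to0}\int_0^{2\pi}|\xi(re^{i\theta})|_\varphi^2\,d\theta\,=\,0 .$$
\end{lem}
\begin{proof}
The function $\psi=\varphi\circ F-\varphi(F(0,\cdot))$ is bounded and psh, and it vanishes on $\{u=0\}$. Put $E=\sum_j|\partial F/\partial s_j|^2_\varphi$ outside $F^{-1}(A)$ and $E=0$ on $F^{-1}(A)$. For a cut-off function $\chi\geq0$ on $\mathbb B$ and every $u$,
$$\int\chi(s)\,E(u,s)\,ds\,\leq\,\frac14\int\psi(u,s)\,\Delta\chi(s)\,ds .$$
The right side is bounded in $u$, which gives the first assertion. The mean of $\psi(\cdot,s)$ over $|u|=r$ decreases to $\psi(0,s)=0$. By dominated convergence, the mean of the right side tends to $0$. Fatou's lemma gives the second assertion.
\end{proof}

We also need to lift small changes of a projection.

\begin{lem}\label{spray}
Let $\pi:X\to\C^n$ be holomorphic and $x\in X$. Let $\delta_1\not\equiv0$ be a holomorphic function vanishing on $X_\sing$ and at the critical points of $\pi$. Then there are a power $\delta$ of $\delta_1$ and a holomorphic map $\sigma$ from a neighborhood of $(x,0)$ in $X\times\C^n$ to $X$ such that:

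\noindent i) the vector fields $V_j=\delta\,\partial/\partial\pi_j$ are holomorphic near $x$;

\noindent ii) $\sigma(y,0)=y$ and $\pi(\sigma(y,t))=\pi(y)+\delta(y)\,t$;

\noindent iii) $\delta(\sigma(y,t))$ is $\delta(y)$ times a unit, and $\sigma(y,t)=y$ if $\delta(y)=0$.

\noindent In particular, $\sigma(\cdot,t)$ maps regular points to regular points.
\end{lem}
\begin{proof}
By the Nullstellensatz, a power $\delta_0$ of $\delta_1$ annihilates the cokernel of $d\pi:T_X\to\cO^n$ near $x$. Put $\delta=\delta_0^2$ and $V_t=\sum t_jV_j$. Then $V_t$ vanishes on $\{\delta=0\}$, and $V_t\delta=\mu_t\delta$ with $\mu_t$ holomorphic and linear in $t$. For small $t$, solve
$$\dot z=\lambda V_t(z),\qquad\dot\lambda=-\lambda^2\mu_t(z),\qquad z(0)=y,\quad\lambda(0)=1,$$
and set $\sigma(y,t)=z(1)$. The product $\lambda\,\delta(z)$ is constant along the solution. Hence $\pi(z)$ has constant velocity $\delta(y)t$, and the assertions follow.
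\end{proof}

\section{Limit discs}

A disc $\gamma:\D\to X$ is called a limit disc if it does not lie in $X_\sing$ and is a locally uniform limit of discs $\gamma_k:\D\to X_\reg$. The goal of this section is

\begin{prop}\label{limit}
Let $\gamma$ be a limit disc and $x=\gamma(u_0)$. Then $(X,x)\cong(\C^n,0)/G$ with $G$ finite and the quotient map \'etale over $X_\reg$. Moreover, $\gamma$ lifts to $\C^n$ near $u_0$.
\end{prop}

We may take $u_0=0$ and $x=0\in X_\sing$. Choose a generic linear projection $\pi:X\to\C^n$. After shrinking $X$ we have $\pi^{-1}(0)=\{x\}$, and we can apply Lemma \ref{spray} with $\delta\circ\gamma\not\equiv0$. After rescaling $u$, the discs are defined on $\D_3$, their values lie in a small neighborhood of $x$ where $\sigma$ is defined, and $\delta\circ\gamma$ vanishes only at $0$. Let $d$ be the order of this zero.

\begin{lem}\label{poly}
After replacing $\gamma$ by another limit disc with center $x$, we may assume in addition that $\gamma$ does not lie in $A$, and that all $\pi\circ\gamma_k$ are polynomials of degree less than a fixed $L>d$. The new discs are defined on $\D_2$.
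\end{lem}
\begin{proof}
For large $k$, write near $\Db_2$
$$\delta\circ\gamma_k=Q_kh_k,\qquad\pi\circ\gamma_k=r_k+Q_kt_k .$$
Here $Q_k\to u^d$ is monic of degree $d$, $h_k$ has no zeros, and $\deg r_k<d$. The functions $h_k,r_k,t_k$ converge to limits $h,r,t$, and $h$ has no zeros. Take a polynomial map $b$ close to $t$ on $\Db_2$ with $r(1)+b(1)\notin\pi(A)$. The discs $\sigma(\gamma_k,(b-t_k)/h_k)$ lie in $X_\reg$ and project to $r_k+Q_kb$. By Lemma \ref{spray}, their limit has the required properties.
\end{proof}

Let $\cP$ be the space of polynomial maps $\C\to\C^n$ of degree less than $L$, and put $p_0=\pi\circ\gamma$. The map $\pi$ is locally biholomorphic along $\gamma(\partial\D)$. So each $p$ in a small ball $\mathcal U\subset\cP$ about $p_0$ has a unique lift $\tilde p$ close to $\gamma$ on a fixed annulus around $\partial\D$, and $\tilde p(u)\in\C^m$ is holomorphic in $(p,u)$. Let $\gamma_p$ be the part of the Laurent series of $\tilde p$ with nonnegative exponents. Define
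$$W=\{p\in\mathcal U\,:\,\tilde p=\gamma_p\},\qquad \ev:\mathcal U\to\C^m,\quad\ev(p)=\gamma_p(0).$$
Then $\ev$ is holomorphic and $W$ is a closed analytic subset. For $p\in W$, $\gamma_p$ is a disc in $X$ lifting $p$. After shrinking $\mathcal U$, it does not lie in $A$, and $\delta\circ\gamma_p$ is a unit times a monic polynomial $Q_p$ of degree $d$ with roots in $\D_{1/2}$.

Call $p\in W$ good if $\gamma_p(\Db)\subset X_\reg$. The other points form a closed analytic subset, by the proper mapping theorem. Since the good points $\pi\circ\gamma_k$ converge to $p_0$, some irreducible component $W_0$ of $W$ through $p_0$ contains a good point. Let $W'$ be the set of good points of $W_0$ at which $W$ is smooth. It is Zariski open and dense in $W_0$.

\begin{lem}\label{tangent}
For $p\in W'$, the space $T_pW$ consists of those $e\in\cP$ of the form $d\pi(\xi)$, where $\xi$ is a holomorphic section of $\gamma_p^*TX$ near $\Db$.
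\end{lem}
\begin{proof}
One inclusion follows by differentiating $\gamma_p$. Conversely, by Cartan's theorems we can write $\xi=\sum a_j\cdot(U_j\circ\gamma_p)$, with holomorphic functions $a_j(u)$ and holomorphic vector fields $U_j$ on $X$. Put
$$\beta_s(u)=\exp\Big(s\sum a_j(u)U_j\Big)(\gamma_p(u)).$$
As in Lemma \ref{poly}, write $\delta\circ\beta_s=Q_sh_s$ and $\pi\circ\beta_s-p-se=r_s+Q_st_s$. Then $r_s$ and $t_s$ are $O(s^2)$. The disc $\sigma(\beta_s,-t_s/h_s)$ lifts $p+se+r_s$. The latter is therefore a curve in $W$ with tangent vector $e$.
\end{proof}

Let $\widehat W$ be the closure of the graph of the meromorphic map
$$p\,\longmapsto\,(T_pW,\ T_pW\cap\ker d\,\ev),\qquad p\in W',$$
in the product of $W_0$ with two Grassmannians. It is an irreducible analytic set, and $\widehat W\to W_0$ is a proper modification. Below, a vector bundle near $\Db$ and its module of sections are denoted by the same letter.

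\begin{lem}\label{lattice}
For each $(p,\tau,\tau')\in\widehat W$ there is a vector bundle $\Lambda$ near $\Db$, with a holomorphic map $\Lambda\to\cO^m$ identifying it with $\gamma_p^*TX$ over $\gamma_p^{-1}(X_\reg)$, such that:

\noindent i) $Q_p\cO^n\subseteq d\pi(\Lambda)$;

\noindent ii) $\tau=\cP\cap d\pi(\Lambda)$, $\tau'=\cP\cap d\pi(u\Lambda)$ and $\dim\tau'=\dim W_0-n$;

\noindent iii) $N$ is bounded on $\Db$ along every section of $\Lambda^*$.
\end{lem}
\begin{proof}
Choose a holomorphic arc in $\widehat W$ starting at the given point, whose projection $p(s)$ lies in $W'$ for $s\neq0$. Put $g(u,s)=\gamma_{p(s)}(u)$. Then $g^{-1}(X_\sing)$ is a finite subset of $\{s=0\}$. The sheaf $(g^*\Omega^1_X)^*\subseteq\cO^m$ is reflexive on a smooth surface. Hence it is locally free, and so it is trivial near $\Db\times\{0\}$. Let $\Lambda_s$ be its restriction to the slice with parameter $s$, and put $\Lambda=\Lambda_0$. Lemma \ref{bounded} gives iii). The sections $V_j\circ g$ show that $Q_{p(s)}\cO^n\subseteq d\pi(\Lambda_s)$, which gives i).

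Let $J(u,s)$ be the matrix of $d\pi$ in a frame. Its determinant has no zeros on $|u|=1$. Thus the number $\nu$ of its zeros in $\D$ is independent of $s$. Since $L>d$, the space $\cP$ surjects onto $\cO^n/uQ_{p(s)}\cO^n$. It follows that, for every small $s$, the subspaces
$$\cP\cap d\pi(\Lambda_s)\quad\text{and}\quad\cP\cap d\pi(u\Lambda_s)$$
have codimensions $\nu$ and $\nu+n$ in $\cP$. For $s\neq0$ they are $T_{p(s)}W$ and $T_{p(s)}W\cap\ker d\,\ev$, by Lemma \ref{tangent}.

If elements $e_s$ of one of these subspaces converge as $s\to0$, then $J(\cdot,s)^{-1}e_s$ converges uniformly on $\partial\D$, hence on $\Db$. So $\tau$ and $\tau'$ are contained in the corresponding subspaces for $s=0$. The dimensions agree, and ii) follows.
\end{proof}

Now consider the discs with center $x$:
$$Z=\{p\in W_0\,:\,\ev(p)=x\}=\{p\in W_0\,:\,p(0)=0\}.$$
This set contains $p_0$ and is defined by $n$ equations. Therefore
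\begin{equation}\label{krull}
\dim_pZ\,\geq\,\dim W_0-n\quad\text{for all }p\in Z.
\end{equation}
The admissible pair gives the opposite inequality.

\begin{lem}\label{count}
There is a smooth point $p_*$ of $Z$ at which equality holds in (\ref{krull}), and over which $\widehat W$ has exactly one point.
\end{lem}
\begin{proof}
Apply Lemma \ref{variation} to the discs $\gamma_p$, with $p$ in a chart of $Z_\reg$, and choose $p_*$ satisfying its conclusion. Take any $(p_*,\tau,\tau')\in\widehat W$, and let $\Lambda$ be given by Lemma \ref{lattice}.

Let $e\in T_{p_*}Z$ be a coordinate vector, and let $\xi$ be the derivative of $\gamma_p$ in the direction $e$. Then $d\pi(\xi)=e$. For a section $\alpha$ of $\Lambda^*$, the function $\alpha(\xi)$ is holomorphic outside a finite subset of $\D$. By (\ref{dual}) and Lemma \ref{lattice} iii),
$$|\alpha(\xi)|\,\leq\,C\,|\xi|_\varphi$$
almost everywhere. So $\alpha(\xi)$ is locally square integrable, hence holomorphic, and it vanishes at $0$. This means that $\xi\in u\Lambda$. Thus $T_{p_*}Z\subseteq\tau'$.

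By (\ref{krull}) and Lemma \ref{lattice} ii), we get $T_{p_*}Z=\tau'$ and equality in (\ref{krull}). Moreover,
$$u\,d\pi(\Lambda)\,=\,T_{p_*}Z+uQ_{p_*}\cO^n .$$
Hence $d\pi(\Lambda)$, and with it $\tau$, is determined by $p_*$.
\end{proof}

\begin{lem}\label{cover}
There are a finite surjective map of normal germs $f:(S,o)\to(X,x)$ and a vector bundle $\mathcal F$ on $S$ which is isomorphic to $f^*TX$ over $f^{-1}(X_\reg)$.
\end{lem}
\begin{proof}
Let $\hat p\in\widehat W$ be the point over $p_*$, and put $k=\dim W_0-n$. Choose a linear map $\lambda:\cP\to\C^k$ which is bijective on $T_{p_*}Z$. Let $S_1$ be an irreducible component of the germ at $\hat p$ of $\{\lambda(p)=\lambda(p_*)\}\subseteq\widehat W$. Then $\dim S_1\geq n$. By Lemma \ref{count}, the fiber of $\ev:S_1\to X$ over $x$ is the single point $\hat p$. So this map of germs is finite and surjective. Let $S$ be the normalization of $S_1$, and let $\mathcal F$ be the pull-back of the tautological bundle $\tau/\tau'$.

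The differential $d\,\ev$ is a holomorphic map from the bundle $\tau$ to $\C^m$. At a point $(p,\tau,\tau')$, write $e\in\tau$ as $d\pi(\xi)$ with $\xi\in\Lambda$. As a $\C^m$-valued function, $\xi$ is holomorphic on $\Db$. On $\partial\D$ it equals the derivative of $\tilde p$ in the direction $e$. Thus $d\,\ev(e)=\xi(0)$. If $\ev(p)\in X_\reg$, it follows that $d\,\ev$ induces an isomorphism $\tau/\tau'\to T_{\ev(p)}X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
Replace $f$ by its Galois closure, with group $\Gamma$. The set $f^{-1}(X_\sing)$ has codimension at least two. So the natural action of $\Gamma$ on $f^*TX$ extends to $\mathcal F$. By averaging, $\mathcal F$ is equivariantly isomorphic to $S\times\mathcal F_o$, where $\mathcal F_o$ is the fiber at $o$. Let $\Gamma_0$ be the kernel of the action on $\mathcal F_o$.

An element of $\Gamma$ fixing a point over $X_\reg$ acts trivially on the fiber of $f^*TX$ there, so it lies in $\Gamma_0$. Hence $f':X'=S/\Gamma_0\to X$ is \'etale over $X_\reg$. A $\Gamma_0$-invariant frame of $\mathcal F$ descends to a frame $U_1,\dots,U_n$ of $TX'$ over $X_\reg$. By normality, the $U_j$ extend to vector fields on $X'$.

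We claim that their values at the base point $o'$ are linearly independent in the Zariski tangent space. Otherwise, after a constant change of frame, $U_1$ vanishes at $o'$. Take a small disc $\beta$ in $X'$ with center $o'$, not lying over $A$, and put
$$F(u,s)=f'\big(\exp(sU_1)(\beta(u))\big).$$
Then $F(0,s)=x$. By Lemma \ref{bounded}, $N$ is bounded on the dual frame. So (\ref{dual}) gives $1\leq C\,|\partial F/\partial s|_\varphi$ outside $F^{-1}(A)$. This contradicts Lemma \ref{variation} and proves the claim.

Consequently $t\mapsto\exp(\sum t_jU_j)(o')$ embeds $(\C^n,0)$ in the irreducible $n$-dimensional germ $X'$. Thus $X'$ is smooth and $X=X'/G$ with $G=\Gamma/\Gamma_0$. The action of $G$ is linearizable by Cartan's lemma. Finally, the original discs $\gamma_k$ lift to $X'$ on a fixed small disc about $u_0$, since they lie in $X_\reg$. By Montel's theorem, so does $\gamma$.
\end{proof}

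\section{Deformation of discs}

Theorem \ref{criterion} follows from Proposition \ref{limit} and

\begin{prop}\label{exist}
Under the assumptions of Theorem \ref{criterion}, there is a limit disc with center $x=\beta(0)$.
\end{prop}

We first construct discs whose centers are close to $x$ and whose boundaries stay away from $X_\sing$. This is the method of Forstneri\v c and Globevnik \cite{FG}.

\begin{lem}\label{proper}
Let $(\Sigma,0)$ be a normal surface germ in a Euclidean space, and put $\rho=|z|^2$. If $a>0$ is small, then every $y\in\Sigma$ with $0<\rho(y)<a$ is the center of a disc $\Db\to\Sigma\setminus\{0\}$ with $a\leq\rho\leq3a$ on its boundary.
\end{lem}
\begin{proof}
Choose $a$ so that $\{0<\rho\leq4a\}$ is smooth and contains no critical point of $\rho$. Take vector fields $U_j$ which vanish at $0$ and span $T\Sigma$ on this set. Put $\Phi(z,t)=\exp(\sum t_jU_j)(z)$, and let $\mathcal K=\{\rho(y)\leq\rho\leq3a\}$. All constants below depend only on $\mathcal K$ and the $U_j$.

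Let $\gamma$ be a disc in $\Sigma\setminus\{0\}$ with boundary in $\mathcal K$. The complex line bundle $\ker\partial\rho$ has a continuous unit section $v$ along $\gamma|_{\partial\D}$. Choose a continuous function $t$ on $\partial\D$ with $\sum t_jU_j=v$ and $|t|\leq C$. Since $\partial\rho\neq0$, there is a continuous function $t'$ with $|t'|\leq C$ which cancels the $\zeta^2$ term in the Taylor expansion below. Then on $\partial\D$,
$$\rho\big(\Phi(\gamma,\zeta t+\zeta^2t')\big)\,=\,\rho(\gamma)+|\zeta|^2+O(|\zeta|^3).$$
Given a small $\eta>0$, replace $t$ and $t'$ by Laurent polynomials within distance $\eta^2$ on $\partial\D$. For large $M$,
$$T(u)=\eta u^Mt(u)+\eta^2u^{2M}t'(u)$$
is a polynomial with $T(0)=0$ and $|T|\leq C\eta$ on $\Db$. The disc $\Phi(\gamma,T)$ has the same center as $\gamma$ and avoids $0$. On its boundary, $\rho$ has increased by an amount between $\frac34\eta^2$ and $\frac54\eta^2$. Start from the constant disc $y$ and repeat this step $k$ times, where $\frac43a\leq k\eta^2\leq\frac32a$. The boundaries stay in $\mathcal K$, and the last disc is as required.
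\end{proof}

Let $\mathcal D$ be the set of maps $\Db\to X$ which are uniform limits of maps $\Db\to X_\reg$ that are continuous on $\Db$ and holomorphic in $\D$. We write $\|\cdot\|$ for the Euclidean supremum norm.

\begin{lem}\label{move}
For a compact set $\mathcal K\subset X_\reg$, there is a constant $C_1$ with the following property. Let $\gamma\in\mathcal D$ with $\gamma(\partial\D)\subseteq\mathcal K$. Let $c(s)$, $s\geq0$, be a $C^1$ path in $X^\circ$ with $c(0)=\gamma(0)$ and $|c'|_\varphi=1$. Then for all sufficiently small $s>0$ there is $\gamma_s\in\mathcal D$ with
$$\gamma_s(0)=c(s),\qquad\|\gamma_s-\gamma\|\,\leq\,C_1s .$$
\end{lem}
\begin{proof}
The disc $\gamma$ meets $X_\sing$ at finitely many points $u_j\in\D$. By Proposition \ref{limit}, it has lifts $\gamma_j$ near $u_j$ through quotient maps $q_j:(\C^n,0)\to X$. Choose small concentric discs $D_j'\Subset D_j$ about $u_j$. For small $\epsilon$ and $u\in\overline{D_j}\setminus D_j'$, the map $q_j$ embeds the ball $\mathbb B(\gamma_j(u),\epsilon)$ in $X_\reg$. Put
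\begin{align*}
M_j&=\{(u,z)\,:\,u\in D_j,\ z\in\mathbb B(\gamma_j(u),\epsilon)\},\\
M_0&=\Big\{(u,y)\in\big(\C\setminus\textstyle\bigcup\overline{D_j'}\big)\times X_\reg\,:\,y\in q_j(\mathbb B(\gamma_j(u),\epsilon))\text{ if }u\in\overline{D_j}\Big\}.
\end{align*}
Glue $M_j$ to $M_0$ by $q_j$ over $D_j\setminus\overline{D_j'}$. We obtain a complex manifold $M$ with a submersion onto $\C$ and a holomorphic map to $X$. The disc $\gamma$ comes from a continuous section of $M$ over $\Db$ which is holomorphic over $\D$.

By \cite[Theorem 1.2]{Fo}, the image of such a section has a neighborhood which is fiberwise biholomorphic to an open subset of a holomorphic vector bundle defined near $\Db$. This bundle is trivial. So we have an open set $\Omega\subseteq\C\times\C^n$, a holomorphic map $\Psi:\Omega\to X$, and a continuous map $w:\Db\to\C^n$, holomorphic in $\D$, with
$$\gamma(u)=\Psi(u,w(u)).$$
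Each $\Psi(u,\cdot)$ is \'etale over $X_\reg$. The set $E=\Psi^{-1}(X_\sing)$ has dimension at most $n-1$ and lies over $\D$. By Lemma \ref{bounded}, $N$ extends to a psh function on the vertical cotangent bundle of $\Omega$.

For $|u|=1$, let $H(u)$ be the pull-back of the Euclidean metric by $\Psi(u,\cdot)$ at $w(u)$. Approximate $H$ by a trigonometric polynomial and apply the matrix Fej\'er--Riesz theorem. This gives a matrix $B(u)$, holomorphic and invertible near $\Db$, with $\frac12H\leq B^*B\leq2H$ on $\partial\D$. Regard its rows $\alpha_i(u)$ as covectors at $(u,w(u))$. Then $N(\alpha_i)$ is subharmonic in $\D$, upper semicontinuous on $\Db$, and at most $\sqrt2\,C_0$ on $\partial\D$. Hence $N(\alpha_i(0))\leq\sqrt2\,C_0$.

Define the small vector $z(s)$ by $\Psi(0,w(0)+z(s))=c(s)$. By (\ref{dual}), we have $|B(0)z'(0)|\leq\sqrt{2n}\,C_0$. Set
$$w_s(u)=w(u)+B(u)^{-1}B(0)z(s),\qquad\gamma_s(u)=\Psi(u,w_s(u)).$$
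Then $\gamma_s(0)=c(s)$, and $|\gamma_s-\gamma|\leq2\sqrt n\,C_0s+o(s)$ on $\partial\D$, hence on $\Db$. The set $\{z-w_s(u):(u,z)\in E\}$ has measure zero in $\C^n$. So almost every small constant translate of $w_s$ gives a disc in $X_\reg$, and $\gamma_s\in\mathcal D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
We may assume that $x$ is singular. Cut $X$ by $n-2$ general functions in the ideal of the curve germ defined by $\beta$. Since $\dim X_\sing\leq n-2$, we get a surface germ which contains this curve and meets $X_\sing$ only at $x$. Apply Lemma \ref{proper} to the normalization of a component containing the curve. We find a compact set $\mathcal K_0\subset X_\reg$ such that, for every small $u\neq0$, the point $\beta(u)$ is the center of a disc in $X_\reg$ with boundary in $\mathcal K_0$.

Choose $\epsilon>0$ so that the closed Euclidean $\epsilon$-neighborhood $\mathcal K$ of $\mathcal K_0$ in $X$ is a compact subset of $X_\reg$. Let $C_1$ be given by Lemma \ref{move}. Parametrize a final segment of the given radius by arc length, as $c:[0,\ell]\to X$ with $c(\ell)=x$. Take it so short that $C_1\ell\leq\epsilon$ and that $c(0)$ is the center of a disc $\gamma_0$ as above.

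Consider the pairs $(t,\gamma)\in[0,\ell]\times\mathcal D$ with $\gamma(0)=c(t)$, ordered by
$$(t,\gamma)\preceq(\tilde t,\tilde\gamma)\quad\Longleftrightarrow\quad\|\tilde\gamma-\gamma\|\leq C_1(\tilde t-t).$$
The discs in all pairs above $(0,\gamma_0)$ have boundary in $\mathcal K$. By the maximum principle, they lie in a fixed compact subset of $X$. A chain of such pairs is a Cauchy net, and its limit is an upper bound. By Zorn's lemma there is a maximal pair $(t,\gamma)$ above $(0,\gamma_0)$. Lemma \ref{move} shows that $t=\ell$. Thus $\gamma$ is a limit disc with center $x$.
\end{proof}

\section{Structure of singular K\"ahler spaces}

\subsection{Local case}
Let $\omega=\ddb\varphi$ be a singular K\"ahler metric near $x$, with $\varphi\geq0$ bounded and $\mathrm{Bis}(\omega)\geq-K$, where $K\geq0$. The metric $e^{-K\varphi}|\cdot|^2_\omega$ on $TX^\circ$ is Griffiths semipositive. Equivalently, the logarithm of
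\begin{equation}\label{norm}
N(\alpha)=e^{K\varphi/2}\,|\alpha|_\omega
\end{equation}
is psh on $T^*X^\circ$. By Definition \ref{metric} ii), $N$ extends to $T^*X_\reg$. So $(\varphi,N)$ is an admissible pair. By Lemma \ref{bounded}, $\omega$ dominates a positive multiple of the Euclidean metric near $x$.

It remains to find a radius of finite length. We use the following case of the Ohsawa--Takegoshi theorem for Nakano semipositive bundles (\cite{Oh}, \cite{GZ1}). On a curve, Nakano and Griffiths semipositivity agree.

\begin{lem}\label{OT}
Let $E$ be a holomorphic vector bundle on $\D\setminus\{0\}$ with a smooth semipositively curved Hermitian metric. For $v\in E_{u_0}$ and $b\geq0$, there is a holomorphic section $\eta$ with $\eta(u_0)=v$ and
$$\int_\D|\eta|^2\,|u|^{-2b}\,\leq\,C\,|u_0|^{-2b}\,|v|^2 ,$$
where $C$ is an absolute constant.
\end{lem}

The next argument is a one-variable form of Guan and Zhou's proof of strong openness \cite{GZ2}.

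\begin{lem}\label{length}
Let $\beta$ be a small disc, holomorphic near $\Db$, with $\beta(0)=x$ and $\beta(\Db\setminus\{0\})\subseteq X^\circ$. Then almost every radius has finite length.
\end{lem}
\begin{proof}
Since $\varphi\circ\beta$ is bounded and subharmonic, $\int_\D|\beta'|_\omega^2<\infty$. Let $I$ be the set of germs at $0$ of holomorphic sections $\eta$ of $\beta^*TX$ on the punctured disc such that $|u|^{-b}|\eta|_\omega\in L^2$ for some $b>0$. As $\C^m$-valued functions they extend across $0$, so $I$ is a submodule of $\cO_0^m$.

Suppose that $\beta'\notin I$. By the theorem on elementary divisors, there is a row vector $\lambda$ of meromorphic germs such that $\lambda(I)\subseteq\cO_0$ and $\lambda(\beta')$ has a pole. Dropping holomorphic parts, we may take its entries to be polynomials in $1/u$.

For small $u_0$, apply Lemma \ref{OT} to the metric $e^{-K\varphi}|\cdot|^2_\omega$, with $v=\beta'(u_0)$ and $b=1/\big|\log|u_0|\big|$. The resulting section $\eta$ belongs to $I$. Therefore
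$$\frac c{|u_0|}\,\leq\,|\lambda(\beta')(u_0)|\,=\,|\lambda(\eta)(u_0)|\,\leq\,\max_{|u|=1/2}|\lambda(\eta)|\,\leq\,C\|\eta\|_{L^2}\,\leq\,C'\,|\beta'(u_0)|_\omega ,$$
with positive constants independent of $u_0$. This contradicts $|\beta'|_\omega\in L^2$. So $\beta'\in I$, and the Cauchy--Schwarz inequality gives $\iint|\beta'(re^{i\theta})|_\omega\,dr\,d\theta<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Normal curves are smooth, so let $n\geq2$. Given the metric, apply Theorem \ref{criterion} to the pair defined by (\ref{norm}) and a disc as in Lemma \ref{length}. Conversely, write a quotient singularity as $\C^n/G$, with $G$ unitary and free in codimension one. The flat metric descends to it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lott}]
The local expansion of $d_p^2$ in \cite[Section 3.3]{Lo} shows that Lott's condition gives a uniform lower bound for the bisectional curvature on $X^\circ$. We verify Definition \ref{metric} ii) by the three circle argument of \cite{Li3}. In this proof we use Lott's normalization, in which $\omega$ is the area form on holomorphic curves.

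Suppose that a smooth function $r$ touches $d_p$ from below at $y\in X^\circ\setminus\{p\}$. Since $d$ is a length metric, $|\nabla r|(y)=1$. Let $\Delta'$ be the Laplacian of a holomorphic curve tangent to $\nabla r$ at $y$. Write $d_{K,p}^2/2=F(d_p)$. The function $\varphi-F(r)$ touches a psh function from above, so at $y$,
$$F''(r)+F'(r)\,\Delta'r\,\leq\,2 .$$
For small $r$ this gives $\Delta'r\leq1/r+Cr$. Put $h(r)=\log r-r$. Then $h'>0$ and $\Delta'h(r)<0$ at $y$, provided $r(y)\leq r_0$ with $r_0=r_0(K)$ small.

Work near a fixed point of $X_\reg$, and decrease $r_0$ so that the balls below lie in a fixed compact part of a chart. Let $f$ be a coordinate function, let $\delta\not\equiv0$ be a holomorphic function vanishing on $A$, and let $p\in X^\circ$. For $0<\epsilon<1$, consider
$$\log|f-f(p)|+\epsilon\log|\delta|-(1-\epsilon)\,h(d_p)\quad\text{on }\{0<d_p\leq r_0\}.$$
This function tends to $-\infty$ at $p$ and along $A$. Near an interior maximum, its first two terms are pluriharmonic. They would define a function $r$ touching $d_p$ from below with $h(r)$ pluriharmonic, which is impossible. So the maximum is attained on $\{d_p=r_0\}$. Letting $\epsilon\to0$ gives $|f-f(p)|\leq Cd_p$, with $C$ independent of $p$. Thus $|df|_\omega\leq C$, and Theorem \ref{local} applies.
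\end{proof}

\subsection{Compact case}
We will apply Theorem \ref{criterion} at the vertex of a cone over $Y$. Two facts about cone metrics are needed. Let $\theta=\ddb\phi$ on a complex manifold $U$, let $a>0$, and put $\rho=|\zeta|^{2a}e^\phi$ on $U\times\C^*$. Then
\begin{equation}\label{cone}
\Omega\,:=\,\ddb\rho\,=\,\rho\,\big(\theta+\sqrt{-1}\,\partial\log\rho\wedge\bar\partial\log\rho\big).
\end{equation}

\begin{lem}\label{conelem}
i) If $\theta$ is a smooth K\"ahler form, then $\mathrm{Bis}(\Omega)\geq0$ if and only if
\begin{equation}\label{FS}
R^\theta(v,\bar v,w,\bar w)\,\geq\,R_0(v,\bar v,w,\bar w):=|v|^2|w|^2+|\langle v,w\rangle|^2 .
\end{equation}

\noindent ii) If $\theta$ is a singular K\"ahler metric satisfying (\ref{FS}) on $U^\circ$, then $\Omega$ is a singular K\"ahler metric.
\end{lem}
\begin{proof}
Absorb a holomorphic factor into $z_0=\zeta^a$ and choose normal coordinates, so that $\phi=|z|^2-\frac14R^\theta(z,\bar z,z,\bar z)+O(|z|^5)$. With $z'=z_0z$, we have
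$$\rho=|z_0|^2+|z'|^2-\tfrac14(R^\theta-R_0)(z',\bar z',z',\bar z')$$
up to terms of order five at $(z_0,z')=(1,0)$. So the curvature of $\Omega$ there is the pull-back of $R^\theta-R_0$. This proves i).

For ii), the differentials of coordinates on $U$ have locally bounded $\Omega$-norm, by (\ref{cone}). We must bound $|d\zeta|_\Omega$, which is psh over $U^\circ$ by i). By homogeneity and extension in codimension two, it suffices to do this at $\zeta=1$, over a polydisc with coordinates $(u,s)$ in which $A=\{u=0\}$.

Let $v$ be a unit vector at $(u_0,s,1)$, where $0<|u_0|<\frac14$. By Lemma \ref{OT} with $b=0$, it extends along $u\mapsto(u,s,1)$ to a holomorphic field $\eta$ with $\int|\eta|^2_\Omega\leq C$. The projection $\eta'$ of $\eta$ to $U$ then has bounded Euclidean $L^2$-norm, so $|\eta'|\leq C$ on $\D_{1/2}$. The function
$$a\,d\zeta(\eta)=\partial\log\rho(\eta)-\partial\phi(\eta')$$
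is holomorphic, and its $L^2(\D_{1/2})$-norm is at most $C(1+\|\partial\phi(\cdot,s)\|_{L^2})$. Hence
$$|d\zeta|_\Omega(u_0,s,1)\,\leq\,C\big(1+\|\partial\phi(\cdot,s)\|_{L^2(\D_{1/2})}\big).$$
Bounded psh functions lie in $W^{1,2}_{\rm loc}$, so the right side is locally integrable in $s$. The sub-mean value inequality in $s$ gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Write $\omega=\omega_0+\ddb f$, with $\omega_0$ a K\"ahler form and $f$ bounded. By the local case, $Y$ has quotient singularities and $\omega\geq c_0\omega_0$ on $Y^\circ$ for some $c_0>0$.

\emph{Step 1.} Let $\alpha$ be a holomorphic $2$-form on $Y_\reg$. If $\alpha\not\equiv0$, then $\ddb\log|\alpha|^2_\omega\geq2\kappa\omega$ on $Y^\circ$. So $\log|\alpha|^2_\omega$ extends to a nonconstant psh function on $Y$, which is impossible. Thus a K\"ahler resolution of $Y$ has $h^{0,2}=h^{2,0}=0$. Quotient singularities are rational, so $H^2(Y,\cO)=0$.

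Let $\mathcal H$ be the sheaf of real pluriharmonic functions. The exponential sequence and the sequence $0\to\mathbb R\to\cO\to\mathcal H\to0$ now show that line bundles span $H^1(Y,\mathcal H)$. Hence
$$\omega_0=\sum a_j\Theta_j ,$$
where $a_j\in\mathbb R$ and the $\Theta_j$ are curvature forms of smooth Hermitian line bundles $\mathcal L_j$.

\emph{Step 2.} The class of $\omega$ may be irrational, so we glue cone metrics which are defined only locally on $Y$. Put $\epsilon=\kappa/2$, so that $\epsilon\omega$ satisfies (\ref{FS}). Fix a finite open cover $\{U_i\}$ of $Y$ such that all $\mathcal L_j$ are trivial near each $\overline{U_i}$. Fix $\chi_i\in C_0^\infty(U_i)$ with $\chi_i\geq0$ and $\max_i\chi_i\equiv1$. Fix $c>0$ with $c\,\ddb\chi_i\geq-\epsilon\omega_0/8$.

Choose rational numbers $a_j'$ close to $a_j$, and put $\omega'=\sum(a_j'-a_j)\Theta_j$. We require $\pm\omega'\leq\omega_0/2$ and $\pm\omega'\leq\omega/2$. On $U_i$ we have $\omega'=\ddb g_i$, where $g_i\to0$ in $C^2$ as $a'\to a$. If $k$ is a common denominator of the $a_j'$, then $\mathcal L=\bigotimes\mathcal L_j^{ka_j'}$ is positive, hence ample. Let
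$$X=\operatorname{Spec}\bigoplus_{l\geq0}H^0(Y,\mathcal L^l).$$
This cone is normal, and the complement of its vertex $o$ is $\mathcal L^{-1}$ minus the zero section. Let $X^\circ$ be the part over $Y^\circ$. On $X\setminus\{o\}$, let $\psi$ be $1/k$ times the logarithm of the squared fiber norm. Then $\ddb\psi=\omega_0+\omega'$. Over $U_i$, set
$$\Omega_i=\ddb\, e^{\epsilon(\psi+f-g_i)} .$$
This is the metric (\ref{cone}) for $\theta=\epsilon\omega$. By Lemma \ref{conelem}, its dual norm extends to a function $N_i$ on $T^*X_\reg$ over $U_i$, with $\log N_i$ psh.

By (\ref{cone}) and $\omega\geq c_0\omega_0$, the ratios of the metrics $\Omega_i$ on overlaps tend to $1$ uniformly as $a'\to a$. We may therefore assume $N_i\leq e^cN_j$ on overlaps. Define
$$N=e^{\epsilon\psi/4}\,\max_i\,e^{c\chi_i}N_i,\qquad\varphi=e^{\epsilon(\psi+f)/2}.$$
Each function $\epsilon\psi/4+c\chi_i+\log N_i$ is psh. Outside the support of $\chi_i$, the $i$-th term can be omitted from the maximum. So $N$ is psh. The function $\varphi$ is strictly psh on $X^\circ$ and bounded near $o$, so it extends to a psh function on $X$. By (\ref{cone}), $\ddb\varphi$ is uniformly equivalent to $e^{-\epsilon\psi/2}\Omega_i$ over $U_i$. Thus
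$$|\alpha(v)|\,\leq\,N_i(\alpha)\,|v|_{\Omega_i}\,\leq\,C\,N(\alpha)\,|v|_\varphi .$$
If $o$ is singular, then $(\varphi,CN)$ is an admissible pair near $o$. On a fiber over $Y^\circ$, $\varphi$ is a multiple of $|\zeta|^{\epsilon/k}$, so the radii have finite length. By Theorem \ref{criterion} and Proposition \ref{limit}, $(X,o)\cong(\C^{n+1},0)/G$, with the quotient map \'etale over $X_\reg$. If $o$ is smooth, the same holds with $G$ trivial.

\emph{Step 3.} The generator of the circle action on $X$ lifts to a $G$-invariant vector field on $(\C^{n+1},0)$. Its flow at time $2\pi$ belongs to $G$. So a finite cover of the circle acts and commutes with $G$. By Cartan's lemma we can linearize both actions together.

If $z$ is a linear function of pure weight, then $\prod_{g\in G}g^*z$ is a nonzero homogeneous function on $X$ vanishing at $o$. Hence all weights are positive. Taking homogeneous elements in the local ring, we identify $\bigoplus H^0(Y,\mathcal L^l)$ with $\C[z_0,\dots,z_n]^G$, up to a rescaling of the grading. Therefore $Y$ is a finite quotient of a weighted projective space.

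\emph{Step 4.} Conversely, let $Y=\mathbb P(a_0,\dots,a_n)/G$. Decompose $\C^{n+1}=\bigoplus_aE_a$ into weight spaces with $G$-invariant Hermitian norms, and put
$$\rho=\sum_a|z_a|^{2/a},\qquad z_a\in E_a .$$
Where all $z_a\neq0$, the form $\ddb\rho$ is a product of cones over $1/a$ times the Fubini--Study metric. By Lemma \ref{conelem} i), it has nonnegative bisectional curvature. The current $\omega=\ddb\log\rho$ descends to $Y$, has continuous potentials, and represents an ample class. By the same lemma it satisfies (\ref{FS}) on a dense Zariski open set. On $\{\rho=1\}$, the form $\ddb\rho$ dominates a multiple of the Euclidean metric, and it agrees with $\omega$ on $\ker\partial\rho$. This gives Definition \ref{metric} ii).
\end{proof}

\end{document}
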